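\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\A{{\cal A}}
\def\H{{\cal H}}
\def\K{{\cal K}}
\def\C{{\mathbb C}}
\def\ot{\mathbin{\bar\otimes}}

\title{\huge On the Split Property and Finiteness of Mutual Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The split property is a qualitative condition, and a normal state of a split pair of von Neumann algebras can have infinite mutual information. We prove that this does not happen for the vacuum. For every translation covariant local net in three or more spacetime dimensions, massive or massless, and for every massive net in two dimensions, the vacuum mutual information across every spacelike collar is finite if and only if the net is split. No nuclearity condition and no conformal or Lorentz symmetry is assumed. The result follows from an inequality, with constants independent of the theory, which bounds mutual information in terms of a fidelity. The same method shows that on bounded regions the vacuum has finite relative entropy with respect to every stationary locally normal state. We also obtain a phase space bound for split nets, and the limits of mutual information for shrinking and receding regions.
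\end{abstract}

\newpage

\section{Introduction}

The entanglement entropy of a region is infinite in QFT, and the mutual information of two separated regions is its standard substitute; see \cite{HS} and the references there. Longo and Xu pointed out in \cite{LX} that even the finiteness of this substitute was an open problem. Finiteness is a hypothesis in Xu's study of duality and global index \cite{X2}. It is also a hypothesis, imposed in addition to the split property, in Kudler-Flam's recent proof of the entropic $c$-theorem \cite{KF}.

An elementary example shows why an additional hypothesis has seemed necessary. A unit vector in $\H_1\otimes\H_2$ with Schmidt weights $p_i$ has mutual information $-2\sum p_i\ln p_i$, and this sum can diverge. The split property (cf. \cite{DL}) only provides a factorization $\H_1\otimes \H_2$ which separates the two regions, and it makes no statement about the decay of the $p_i$.

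Accordingly, the known finiteness results rest on explicit formulas or on counting states. Free fermions and related chiral nets are treated in \cite{LX} and \cite{X1}. Panebianco and Wegener \cite{PW} prove finiteness under modular $p$-nuclearity with $p<1$. Very recently Xu \cite{X3} proved it for all diffeomorphism covariant nets on the circle, using the trace class theorem of Henriques and Tener \cite{HT}. Nuclearity implies the split property \cite{BW,BDF}. In the opposite direction, for general nets, one has only a compactness statement with no rate \cite{BDL}.

Our main result (Th.~\ref{main}) is that no counting of states is needed. Let $\A$ be a local net on $d$-dimensional Minkowski space with positive energy and a unique vacuum, where either $d\geq 3$, or $d=2$ and there is a mass gap. Then
$$
\A \text{ is split}\quad\Longleftrightarrow\quad I(\A(O_1):\A(O_2)')<\infty \ \text{ for all } O_1\Subset O_2 .
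$$
Here $I$ is the vacuum mutual information and $O_1,O_2$ are double cones. So in these theories the finiteness problem has a complete answer.

The equivalence comes from an inequality. To illustrate it, let $d\geq3$ and let $O_r$ be the double cone of radius $r$ centered at the origin. Let $F$ be the fidelity between the vacuum and the product of its restrictions to $\A(O_{r+\delta})$ and $\A(O_{R-\delta})'$, where $r+\delta<R-\delta$. Then
\begin{equation}\label{intro}
I(\A(O_r):\A(O_R)')\leq C_d\,\frac{R}{\delta}\,(1-\ln F)^2 ,
\end{equation}
where $C_d$ depends only on $d$. For an arbitrary state, $-2\ln F$ is a lower bound for the mutual information of the same pair, and no upper bound in terms of $F$ is possible. For the vacuum, (\ref{intro}) gives one after an arbitrarily small change of the regions.

The proof starts from a vector which is dominated by a product state and is not orthogonal to the vacuum $\Omega$. We alternate two operations on it. The first is an average over short time translations which approximates $e^{-yH}$. It keeps the domination, with a larger constant and for slightly smaller regions. Repeating this operation alone moves the vector towards $\Omega$ too slowly when there are massless excitations. The second operation is a polar decomposition in the exterior algebra $\A(O_R)'$. Our key observation is that it costs nothing, and that it puts the vector in the closure of $\A(O_R)_{sa}\Omega$. On that real subspace locality forces $e^{-yH}$ to be a strict contraction modulo $\Omega$, with or without a mass gap (Prop.~\ref{low}). After $n$ rounds the distance to $\Omega$ is $O(2^{-n})$ and the constant of domination is $e^{O(n^2)}$. This is enough for Kosaki's formula to give a finite relative entropy.

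Several of the ingredients have earlier sources. The time average is a Carleman type formula, and related function theory is used in \cite{Fre} and \cite{BDF}. The polar decomposition is the one behind Uhlmann's transition probability \cite{Uhl}. Prop.~\ref{low} is a variant of the cluster estimate of Araki, Hepp and Ruelle \cite{AHR}. Reaching the vacuum by averaging product vectors over a symmetry group appears, for rotations of the circle, in \cite{HT}. Improving a product vector by an approximate ground state projection is familiar from area laws for spin chains \cite{ALV}.

The paper is arranged as follows. In \S\ref{prelim} we recall relative entropy and derive a criterion for its finiteness. In \S\ref{positive} we carry out the iteration for an arbitrary positive Hamiltonian. In \S\ref{nets} we prove the main theorem, and then treat stationary states (Th.~\ref{stationary}) and singular limits (Th.~\ref{limits}). In \S\ref{two} we discuss nets on the circle and in two dimensions, including the gapless two dimensional case which our theorem leaves open.

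\section{Preliminaries}\label{prelim}

\subsection{Relative entropy, mutual information and fidelity}

Inner products are antilinear in the first variable, and $\omega_\xi=\langle\xi,\cdot\,\xi\rangle$. We write $\odot$ for the algebraic tensor product and $\ot$ for the von Neumann tensor product. Araki's relative entropy is denoted by $S(\psi,\varphi)$. We need the following properties (cf. Ch.~5 of \cite{OP}). Part (3) is Kosaki's variational formula \cite{Kos}, with the infimum taken inside the integral.

\begin{theorem}\label{facts}
Let $\psi,\varphi$ be normal states on a von Neumann algebra $M$.

(1) $S(\psi,\varphi)\geq0$, and it does not increase when both states are restricted to a von Neumann subalgebra.

(2) If $M=M_1\ot M_2$, $\varphi=\varphi_1\otimes\varphi_2$, and $\psi_i$ is the restriction of $\psi$ to $M_i$, then
$$S(\psi,\varphi)=S(\psi,\psi_1\otimes\psi_2)+S(\psi_1,\varphi_1)+S(\psi_2,\varphi_2).$$

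(3) For $t>0$ put
$$q(t):=\inf_{x\in M}\left\{\psi\big((1-x)^*(1-x)\big)+t^{-1}\varphi(xx^*)\right\}.$$
Then $0\leq q(t)\leq\min(1,1/t)$, and
$$S(\psi,\varphi)=\int_0^1(1-q(t))\frac{dt}{t}-\int_1^\infty q(t)\frac{dt}{t}.$$
\end{theorem}

Fix a unit vector $\Omega$ in a Hilbert space $\H$. We write $\omega$ for $\omega_\Omega$ and for its restrictions. Let $N,Y$ be commuting von Neumann algebras on $\H$, and let $\pi$ be the representation $a\otimes b\mapsto ab$ of $N\odot Y$. The pair $(N,Y)$ is {\bf split} if there is a type I factor between $N$ and $Y'$.

For a normal positive functional $\varphi$ on $N\ot Y$, the notation $\omega_\xi\leq\varphi$ means that
$$\|\pi(z)\xi\|^2\leq\varphi(z^*z),\qquad \forall z\in N\odot Y.$$

\begin{definition}
If $\omega\pi$ extends to a normal state on $N\ot Y$, again denoted by $\omega$, the {\bf mutual information} is $I(N:Y):=S(\omega,\omega\otimes\omega)$. Otherwise $I(N:Y):=\infty$. The {\bf fidelity} is
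$$F(N,Y):=\sup\{|\langle\Omega,\xi\rangle| : \xi\in\H,\ \omega_\xi\leq\omega\otimes\omega\}.$$
\end{definition}

The vectors in the last formula form a weakly compact subset of the unit ball, so the supremum is attained and is at most $1$. Passing to subalgebras can only decrease $I$ and increase $F$. If $\Omega$ is cyclic for $N$ and $\omega\pi$ has a normal extension, then $\pi$ is its GNS representation, so $\pi$ extends to a normal representation of $N\ot Y$ on $\H$.

\begin{lemma}\label{splitF}
If $(N,Y)$ is split, then $F(N,Y)>0$.
\end{lemma}

\begin{proof}
Write $\H=\H_1\otimes\H_2$ with $N$ acting on $\H_1$ and $Y$ acting on $\H_2$. Let $\Omega=\sum_i\sqrt{p_i}\,e_i\otimes f_i$ be a Schmidt decomposition with $p_1>0$. Then $p_1\omega_{e_1}\leq\omega$ on $N$ and $p_1\omega_{f_1}\leq\omega$ on $Y$. Hence $\xi=p_1e_1\otimes f_1$ satisfies $\omega_\xi\leq\omega\otimes\omega$, and $\langle\Omega,\xi\rangle=p_1^{3/2}$.
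\end{proof}

\subsection{A criterion for finite relative entropy}

In this subsection $\pi$ is a normal representation of a von Neumann algebra $M$ on $\H$, $\psi=\omega\pi$, and $\varphi$ is a normal state on $M$. The function $q$ is the one in Th.~\ref{facts}.

\begin{lemma}\label{qbound}
If $\langle\Omega,v\rangle=1$ and $\omega_v\pi\leq C\varphi$, then $q(t)\geq(\|v\|^2+Ct)^{-1}$. In particular
$$1-q(t)\leq\|v-\Omega\|^2+Ct .$$
\end{lemma}

\begin{proof}
For $x\in M$ we have $1=\langle v,\pi(1-x)\Omega\rangle+\langle\pi(x^*)v,\Omega\rangle$. By Cauchy--Schwarz,
\begin{align*}
1&\leq\|v\|\,\|\pi(1-x)\Omega\|+\big(C\varphi(xx^*)\big)^{1/2}\\
&\leq(\|v\|^2+Ct)^{1/2}\big(\|\pi(1-x)\Omega\|^2+t^{-1}\varphi(xx^*)\big)^{1/2}.
\end{align*}
This gives the first inequality. The second follows because $\|v\|^2=1+\|v-\Omega\|^2$.
\end{proof}

\begin{proposition}\label{criterion}
Let $0<F\leq1$, $D=-\ln F$ and $a>0$. Assume that for every $n\geq1$ there is a vector $v_n$ with
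$$\langle\Omega,v_n\rangle=1,\qquad\|v_n-\Omega\|\leq2^{-n}F^{-1},\qquad\omega_{v_n}\pi\leq2^nF^{-2}e^{6an^2}\varphi .$$
Then $S(\psi,\varphi)\leq12(1+D)+150\,a\,(1+D)^2$.
\end{proposition}

\begin{proof}
Put $\lambda_n=3n\ln2+6an^2$. By Lemma \ref{qbound},
$$1-q(e^{-\lambda})\leq2\cdot4^{-n}F^{-2},\qquad\forall\lambda\geq\lambda_n .$$
Let $k=\lfloor\log_2F^{-1}\rfloor+1$. Then $4^{-k}F^{-2}\leq1$ and $1\leq k\leq\frac32(1+D)$. By (3) of Th.~\ref{facts},
\begin{align*}
S(\psi,\varphi)&\leq\int_0^\infty(1-q(e^{-\lambda}))\,d\lambda
\leq\lambda_k+\sum_{j\geq0}2\cdot4^{-j}(\lambda_{k+j+1}-\lambda_{k+j})\\
&=(3k+8)\ln2+a\left(6k^2+32k+\tfrac{80}{3}\right)\leq8k+65ak^2 .
\end{align*}
The claim follows from the bound on $k$.
\end{proof}

The next lemma will be used only in \S\ref{singular}.

\begin{lemma}\label{decreasing}
Let $M_k$ be a decreasing sequence of von Neumann subalgebras of $M$. Assume that $S(\psi,\varphi)<\infty$ and that $\psi=\varphi$ on $\bigcap_kM_k$. Then $S(\psi|_{M_k},\varphi|_{M_k})\to0$.
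\end{lemma}

\begin{proof}
Choose $x_k$ in the unit ball of $M_k$ at which $|\psi-\varphi|$ is within $1/k$ of the norm of $(\psi-\varphi)|_{M_k}$. Every $\sigma$-weak cluster point of $(x_k)$ lies in $\bigcap_kM_k$, so these norms decrease to $0$.

Let $\xi_\psi,\xi_\varphi$ represent the two states in the natural cone of $M_k$. By the Powers--St\o rmer inequality, $F_k:=\langle\xi_\psi,\xi_\varphi\rangle\to1$. Let $q_k$ be the function $q$ for $M_k$. Lemma \ref{qbound}, applied to $\xi_\psi$ and $v=\xi_\varphi/F_k$, gives $q_k(t)\geq F_k^2/(1+t)$. Also $1-q_k\leq1-q$, and $(1-q(t))/t$ is integrable on $(0,1)$ because $S(\psi,\varphi)<\infty$. By Fatou's lemma,
$$\limsup_kS(\psi|_{M_k},\varphi|_{M_k})\leq\int_0^1\frac{dt}{1+t}-\int_1^\infty\frac{dt}{t(1+t)}=0.\qedhere$$
\end{proof}

\section{Positive energy and mutual information}\label{positive}

Throughout this section $H\geq0$ is a self-adjoint operator on $\H$ with kernel $\C\Omega$, and $\alpha_t=\mathrm{Ad}\,e^{itH}$. For a von Neumann algebra $N$ on $\H$ and $r\geq0$ we set
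$$N_r:=\bigvee_{|t|\leq r}\alpha_t(N).$$

\begin{definition}
A von Neumann algebra $M$ on $\H$ has {\bf relaxation time} $y>0$ if
$$\|e^{-yH}x\Omega\|\leq\tfrac14\|x\Omega\|$$
for all self-adjoint $x\in M$ with $\omega(x)=0$.
\end{definition}

This property passes to subalgebras. If the spectrum of $H$ does not meet $(0,m)$, then every $M$ has relaxation time $2/m$. Without a gap, the restriction to self-adjoint $x$ is essential, since $M\Omega$ is usually dense in $\H$.

\subsection{Approximating the vacuum}

The next two lemmas supply the two operations described in the introduction.

\begin{lemma}\label{filter}
Given $y,\epsilon>0$, there is $g\in L^1(-\epsilon,\epsilon)$ with $\|g\|_1\leq e^{3y/\epsilon}$ such that $f(E):=\int_{-\epsilon}^\epsilon g(t)e^{itE}dt$ satisfies
$$f(0)=1,\qquad|f(E)|\leq\tfrac65e^{-yE}+\tfrac15,\quad\forall E\geq0.$$
\end{lemma}

\begin{proof}
Let $P(t)=y/(\pi(t^2+y^2))$ and $\beta=\arctan(\epsilon/y)$, so that $\theta:=\int_{-\epsilon}^\epsilon P=2\beta/\pi$. Let $h$ be the harmonic measure of $(-\epsilon,\epsilon)$ in the upper half plane. Then $h(iy)=\theta$. Let $\tilde h$ be the harmonic conjugate of $h$ with $\tilde h(iy)=0$, and put
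$$G=6^{(h+i\tilde h-\theta)/\theta}.$$
The function $G$ is bounded and analytic, and $G(iy)=1$. Its boundary values have modulus $6^{(1-\theta)/\theta}$ on $(-\epsilon,\epsilon)$ and modulus $1/6$ for $|t|>\epsilon$.

For $E\geq0$ the Poisson formula gives $e^{-yE}=\int_{\mathbb R}P(t)G(t)e^{itE}dt$. Hence $f_0(E):=\int_{-\epsilon}^\epsilon P(t)G(t)e^{itE}dt$ satisfies
$$|f_0(E)-e^{-yE}|\leq(1-\theta)/6 .$$
In particular $|f_0(0)|\geq\max(5/6,\theta)$. Take $g=PG/f_0(0)$ on $(-\epsilon,\epsilon)$. Then $f$ has the stated properties, and $\|g\|_1\leq6^{(1-\theta)/\theta}$. Finally
$$\frac{1-\theta}{\theta}=\frac{\pi/2-\beta}{\beta}\leq\frac{\pi}{2}\,\frac{\cos\beta}{\sin\beta}=\frac{\pi y}{2\epsilon},$$
and $\frac\pi2\ln6<3$.
\end{proof}

\begin{lemma}\label{align}
Let $\Omega$ be cyclic and separating for a von Neumann algebra $B$, and let $\langle\Omega,v\rangle=1$. There is a contraction $u\in B$ such that $w=uv$ has the following properties:

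(1) $\langle\Omega,w\rangle=1$ and $\|w-\Omega\|\leq\|v-\Omega\|$;

(2) $w-\Omega$ is a limit of vectors $x\Omega$ with $x=x^*\in B'$ and $\omega(x)=0$.
\end{lemma}

\begin{proof}
Consider the normal functional $\rho(b)=\langle\Omega,bv\rangle$ on $B$. We have $\|\rho\|\geq\rho(1)=1$. By polar decomposition (cf. \cite{Tak}) there is a partial isometry $u_0\in B$ such that $b\mapsto\rho(bu_0)$ is positive and $\rho(u_0)=\|\rho\|$. Put $u=u_0/\|\rho\|$.

Ad (1): We have $\langle\Omega,w\rangle=1$, and so
$$\|w-\Omega\|^2=\|w\|^2-1\leq\|v\|^2-1=\|v-\Omega\|^2 .$$

Ad (2): The functional $b\mapsto\langle\Omega,bw\rangle$ is hermitian on $B$, that is, $\langle b^*\Omega,w\rangle=\langle w,b\Omega\rangle$ for all $b\in B$. So $w$ is fixed by the adjoint of the Tomita operator of $(B,\Omega)$. This adjoint is the closure of $x\Omega\mapsto x^*\Omega$, $x\in B'$. Hence there are $x_j\in B'$ with $x_j\Omega\to w$ and $x_j^*\Omega\to w$. Replacing $x_j$ by its real part, we may assume $x_j=x_j^*$. Since $\omega(x_j)\to1$, the vectors $(x_j-\omega(x_j))\Omega$ converge to $w-\Omega$.
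\end{proof}

\begin{proposition}\label{iteration}
Let $y,\delta>0$. For $0\leq r\leq\delta$ let $B_r$ be a von Neumann algebra for which $\Omega$ is cyclic and separating, such that $B_r'$ has relaxation time $y$. Let $\K_r$ be subsets of $\H$ such that:

(a) $u\K_r\subset\K_r$ for every contraction $u\in B_r$;

(b) if $\xi\in\K_r$, $0<\epsilon\leq r$ and $\int_{-\epsilon}^\epsilon|g|\leq1$, then $\int_{-\epsilon}^\epsilon g(t)e^{itH}\xi\,dt\in\K_{r-\epsilon}$.

\noindent Assume that $\K_\delta$ contains a vector $\xi$ with $\|\xi\|\leq1$ and $\langle\Omega,\xi\rangle=F>0$. Then for every $n\geq1$ there is a vector $v_n\in F^{-1}e^{3n^2y/\delta}\K_0$ with
$$\langle\Omega,v_n\rangle=1,\qquad\|v_n-\Omega\|\leq2^{-n}F^{-1}.$$
\end{proposition}

\begin{proof}
Fix $n$, put $\epsilon=\delta/n$, and let $f$ be given by Lemma \ref{filter}. We construct vectors $\xi_0,\dots,\xi_n$ with
$$\xi_k\in F^{-1}e^{3ky/\epsilon}\K_{\delta-k\epsilon},\qquad\langle\Omega,\xi_k\rangle=1,\qquad\|\xi_k-\Omega\|\leq2^{-k}F^{-1},$$
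and then take $v_n=\xi_n$.

The vector $\xi_0=\xi/F$ has these properties, since $\|\xi_0-\Omega\|^2=\|\xi_0\|^2-1$. Suppose that $\xi_k$ is given and $k<n$. Apply Lemma \ref{align} to $B_{\delta-k\epsilon}$ and $\xi_k$ to obtain $w$, and set
$$\xi_{k+1}:=f(H)w=\Omega+f(H)(w-\Omega).$$
By (a), (b) and the bound on $\|g\|_1$, this vector lies in $F^{-1}e^{3(k+1)y/\epsilon}\K_{\delta-(k+1)\epsilon}$. Since $w-\Omega\perp\Omega$ and $H\Omega=0$, we have $\langle\Omega,\xi_{k+1}\rangle=1$. By (2) of Lemma \ref{align} and the definition of relaxation time,
$$\|e^{-yH}(w-\Omega)\|\leq\tfrac14\|w-\Omega\| .$$
Therefore
$$\|\xi_{k+1}-\Omega\|\leq\left(\tfrac65\cdot\tfrac14+\tfrac15\right)\|w-\Omega\|\leq\tfrac12\|\xi_k-\Omega\|.\qedhere$$
\end{proof}

\subsection{Mutual information is bounded by fidelity}

\begin{theorem}\label{abstract}
Let $N,Y$ be von Neumann algebras on $\H$, each having $\Omega$ as a cyclic vector. Assume that $N_\delta$ and $Y_\delta$ commute for some $\delta>0$, that $Y'$ has relaxation time $y$, and that $F:=F(N_\delta,Y_\delta)>0$. Put $D=-\ln F$ and $a=y/\delta$.

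(1) There are a normal state $\sigma$ on $Y$ and vectors $v_n$, $n\geq1$, such that $\langle\Omega,v_n\rangle=1$, $\|v_n-\Omega\|\leq2^{-n}F^{-1}$, and for the pair $(N,Y)$
$$\omega_{v_n}\leq2^nF^{-2}e^{6an^2}\,\omega\otimes\sigma .$$

(2) $I(N:Y)\leq12(1+D)+150\,a\,(1+D)^2$.
\end{theorem}

\begin{proof}
Ad (1): Take $B_r=Y_r$. The vector $\Omega$ is cyclic for $Y_r$, and it is separating for $Y_r$ because $N\subset Y_r'$. Since $Y_r'\subset Y'$, the algebra $Y_r'$ has relaxation time $y$.

Let $\K_r$ be the set of all $\xi\in\H$ such that $\omega_\xi\leq\omega\otimes\tau$ for the pair $(N_r,Y_r)$, for some normal positive functional $\tau$ on $Y_r$ with $\tau(1)\leq1$. We allow $\tau$ to depend on $\xi$. This is what makes (a) of Prop.~\ref{iteration} true: if $\tau$ works for $\xi$, then $\tau(u^*\cdot u)$ works for $u\xi$.

To check (b), let $z\in N_{r-\epsilon}\odot Y_{r-\epsilon}$ and $|t|\leq\epsilon$. Then $(\alpha_{-t}\otimes\alpha_{-t})(z)\in N_r\odot Y_r$. Since $\omega\alpha_{-t}=\omega$, we get
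$$\|\pi(z)e^{itH}\xi\|^2=\|\alpha_{-t}(\pi(z))\xi\|^2\leq(\omega\otimes\tau\alpha_{-t})(z^*z).$$
By Cauchy--Schwarz,
$$\Big\|\pi(z)\int g(t)e^{itH}\xi\,dt\Big\|^2\leq\int|g(t)|\,\|\pi(z)e^{itH}\xi\|^2dt\leq(\omega\otimes\bar\tau)(z^*z).$$
Here $\bar\tau=\int|g(t)|\,\tau\alpha_{-t}\,dt$ is a normal positive functional on $Y_{r-\epsilon}$ with $\bar\tau(1)\leq1$. So (b) holds.

By the definition of $F$, the set $\K_\delta$ contains a vector $\xi$ with $\|\xi\|\leq1$ and $\langle\Omega,\xi\rangle=F$. Prop.~\ref{iteration} gives vectors $v_n$ with $\omega_{v_n}\leq F^{-2}e^{6an^2}\omega\otimes\sigma_n$. By increasing $\sigma_n$ we may assume that it is a normal state on $Y$. Now take $\sigma=\sum_{n\geq1}2^{-n}\sigma_n$.

Ad (2): Each $\omega_{v_n}\pi$ is dominated on $N\odot Y$ by a normal functional. So it extends to a normal positive functional $\psi_n$ on $N\ot Y$ which obeys the same bound. The norm of a normal functional on $N\ot Y$ equals the norm of its pull-back to the maximal $C^*$-tensor product, on which $\pi$ is contractive. Hence
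$$\|\psi_n-\psi_k\|\leq\|v_n-v_k\|\,(\|v_n\|+\|v_k\|).$$
It follows that $\psi_n$ converges in norm to a normal state which extends $\omega\pi$. So $\pi$ extends to a normal representation of $N\ot Y$, and $\psi_n=\omega_{v_n}\pi$.

By (1) and Prop.~\ref{criterion}, $S(\omega,\omega\otimes\sigma)$ satisfies the stated bound. By (2) of Th.~\ref{facts}, $I(N:Y)\leq S(\omega,\omega\otimes\sigma)$.
\end{proof}

The converse direction is essentially known (cf. \cite{Bor}, \cite{Buc}, \cite{BDF}). We include a proof because we do not assume that our algebras are factors.

\begin{lemma}\label{converse}
Let $\Omega$ be cyclic for $N$ and for $Y$, and separating for $N\vee Y$. If $N_\delta$ and $Y_\delta$ commute and $I(N_\delta:Y_\delta)<\infty$ for some $\delta>0$, then $(N,Y)$ is split.
\end{lemma}

\begin{proof}
The representation $\pi$ is normal on $N_\delta\ot Y_\delta$. Let $e\neq0$ be its central support. We show that $\pi$ is injective on $N\ot Y$.

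Let $x\in N\ot Y$ be positive with $\pi(x)=0$. For $|t|\leq\delta$ the element $x_t=(\alpha_t\otimes\alpha_t)(x)$ lies in $N_\delta\ot Y_\delta$, and $\pi(x_t)=\alpha_t(\pi(x))=0$. Hence $ex_t=0$. With $H_2=H\otimes1+1\otimes H$ this gives
$$e\,e^{itH_2}x(\Omega\otimes\Omega)=0,\qquad|t|\leq\delta .$$
Since $H_2\geq0$, the left side extends analytically to the upper half plane, so it vanishes for all $t$. Averaging over $t$ we obtain $(\omega\otimes\omega)(x)\,e(\Omega\otimes\Omega)=0$. The vector $\Omega\otimes\Omega$ is separating for $N_\delta\ot Y_\delta$, so $(\omega\otimes\omega)(x)=0$ and $x=0$.

Thus $\pi$ is an isomorphism of $N\ot Y$ onto $N\vee Y$. Both algebras have cyclic and separating vectors, so $\pi=\mathrm{Ad}\,W$ for a unitary $W:\H\otimes\H\to\H$. The type I factor $W(B(\H)\otimes1)W^*$ lies between $N$ and $Y'$.
\end{proof}

\section{Nets on Minkowski space}\label{nets}

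By a {\bf net} on Minkowski space of dimension $d=s+1\geq2$ we mean a map $O\mapsto\A(O)$ from open double cones to von Neumann algebras on $\H$ with the following properties (cf. \cite{Haag}).
\begin{itemize}
\item It preserves inclusions, and algebras of spacelike separated double cones commute.
\item It is covariant under a strongly continuous unitary representation $U$ of the translations, whose spectrum lies in the cone $p_0\geq|\vec p\,|$.
\item The $U$-invariant vectors are the multiples of $\Omega$, and $\Omega$ is cyclic for every $\A(O)$.
\end{itemize}
The generator $H$ of time translations is then as in \S\ref{positive}. The net has a {\bf mass gap} $m>0$ if the spectrum of $H$ does not meet $(0,m)$.

We write $O_1\Subset O_2$ if the closure of $O_1$ lies in $O_2$, and $O_R=\{|t|+|\vec x|<R\}$ for a radius $R>0$. The net is {\bf split} if the pair $(\A(O_1),\A(O_2)')$ is split whenever $O_1\Subset O_2$.

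\subsection{A low energy estimate}

\begin{proposition}\label{low}
Let $d\geq3$. There is a constant $c_d$, depending only on $d$, such that $\A(O_R)$ has relaxation time $c_dR$ for every net $\A$ and every $R>0$.
\end{proposition}

\begin{proof}
Let $x=x^*\in\A(O_R)$ with $\omega(x)=0$ and $\|x\Omega\|=1$. Let $\mu$ be the energy-momentum spectral measure of $x\Omega$. It is a probability measure carried by $\{p_0\geq|\vec p\,|,\ p_0>0\}$.

If $|\vec a|>|t|+2R$, then $x$ commutes with its translates by $(t,\pm\vec a)$, so the numbers $\langle x\Omega,U(t,\pm\vec a)x\Omega\rangle$ are real. Adding their imaginary parts we get
$$\int\sin(p_0t)\cos(\vec p\cdot\vec a)\,d\mu(p)=0 .$$
We integrate this over $0\leq t\leq R$. Put $w(p_0)=(1-\cos Rp_0)/p_0$, and note that $0\leq w\leq R$. The function
$$G(\vec a):=\int w(p_0)\cos(\vec p\cdot\vec a)\,d\mu(p)$$
vanishes for $|\vec a|>3R$, and $|G|\leq R$ everywhere. Hence for $E>0$
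$$\int w(p_0)e^{-|\vec p\,|^2/2E^2}d\mu(p)=\Big(\frac{E^2}{2\pi}\Big)^{s/2}\int e^{-E^2|\vec a|^2/2}G(\vec a)\,d\vec a\leq\gamma R(RE)^s,$$
where $\gamma$ depends only on $s$.

The integrand on the left is nonnegative. Suppose that $RE\leq1$ and $E/2<p_0\leq E$. Then $w(p_0)\geq R^2p_0/3\geq R^2E/6$, and $|\vec p\,|\leq E$ by the spectrum condition. Therefore
$$\mu\{E/2<p_0\leq E\}\leq10\gamma(RE)^{s-1}.$$
Since $s\geq2$, we can sum over the values $E,E/2,E/4,\dots$ to get
$$\mu\{p_0\leq E\}\leq20\gamma(RE)^{s-1}.$$
Choose $\kappa\in(0,1]$ with $20\gamma\kappa^{s-1}\leq1/32$, and take $E=\kappa/R$ and $y=2/E$. Then
$$\|e^{-yH}x\Omega\|^2\leq\tfrac1{32}+e^{-4}\leq\tfrac1{16}.$$
So we may take $c_d=2/\kappa$.
\end{proof}

For the rest of \S\ref{nets} we assume that {\it either $d\geq3$ or $\A$ has a mass gap.} In both cases every $\A(O)$ has a relaxation time.

\subsection{The main theorem}

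\begin{theorem}\label{main}
Let $\A$ be a net, and assume that $d\geq3$ or that $\A$ has a mass gap. The following are equivalent:

(1) $\A$ is split;

(2) $F(\A(O_1),\A(O_2)')>0$ whenever $O_1\Subset O_2$;

(3) $I(\A(O_1):\A(O_2)')<\infty$ whenever $O_1\Subset O_2$.

\noindent Moreover, let $r,\delta>0$ with $r+\delta<R-\delta$, and put $D=-\ln F(\A(O_{r+\delta}),\A(O_{R-\delta})')$. Then
\begin{equation}\label{bound}
I(\A(O_r):\A(O_R)')\leq12(1+D)+150\,\frac y\delta\,(1+D)^2,
\end{equation}
with $y=c_dR$ if $d\geq3$, and with $y=2/m$ if there is a mass gap $m$.
\end{theorem}

\begin{proof}
Lemma \ref{splitF} shows that (1) implies (2).

Let $O_1\Subset O_2$, and put $N=\A(O_1)$ and $Y=\A(O_2)'$. Choose double cones with $O_1\Subset\tilde O_1\Subset\tilde O_2\Subset O_2$. For small $\delta>0$ and $|t|\leq\delta$, the time translate of $O_1$ by $t$ lies in $\tilde O_1$, and the time translate of $O_2$ by $t$ contains $\tilde O_2$. Hence
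$$N_\delta\subset\A(\tilde O_1),\qquad Y_\delta\subset\A(\tilde O_2)' .$$
Each of $N$, $Y$ and $N'\cap Y'$ contains the algebra of a double cone. So $\Omega$ is cyclic for $N$ and for $Y$, and separating for $N\vee Y$. The algebra $Y'=\A(O_2)$ has a relaxation time.

If (2) holds, then $F(N_\delta,Y_\delta)>0$, and Th.~\ref{abstract} gives $I(N:Y)<\infty$. So (2) implies (3). If (3) holds, then $I(N_\delta:Y_\delta)<\infty$, and Lemma \ref{converse} shows that $(N,Y)$ is split. So (3) implies (1).

For $N=\A(O_r)$ and $Y=\A(O_R)'$ we have $N_\delta\subset\A(O_{r+\delta})$ and $Y_\delta\subset\A(O_{R-\delta})'$. Now (\ref{bound}) follows from Th.~\ref{abstract} and Prop.~\ref{low}.
\end{proof}

Inequality (\ref{intro}) follows from (\ref{bound}), since $R>\delta$. Note that (\ref{bound}) involves only one pair of regions. It therefore also applies to nets which are split only beyond some minimal distance.

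The next corollary is the property called finite mutual information in \cite{X2}, now on Minkowski space.

\begin{corollary}\label{many}
Let $\A$ be split, and let $O_1,\dots,O_n$ be double cones with mutually spacelike closures. Let $\omega^\otimes$ be the product of the restrictions of $\omega$ to the $\A(O_j)$. Then $S(\omega,\omega^\otimes)<\infty$.
\end{corollary}

\begin{proof}
By the split property, $\bigvee_j\A(O_j)$ is naturally isomorphic to the tensor product of the $\A(O_j)$. By (2) of Th.~\ref{facts},
\begin{equation}\label{chain}
S(\omega,\omega^\otimes)=\sum_{j=1}^{n-1}I\big(\A(O_j):\A(O_{j+1})\vee\dots\vee\A(O_n)\big).
\end{equation}
Choose $\tilde O_j\Supset O_j$ spacelike to the other double cones. The $j$-th term is at most $I(\A(O_j):\A(\tilde O_j)')$, which is finite by Th.~\ref{main}.
\end{proof}

The relative entropy of entanglement studied in \cite{HS} is bounded by the mutual information, so it too is finite across every collar in a split net.

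We also obtain a decay rate from the split property alone. Consider the map
$$\Xi:\A(O_1)\to(\A(O_2)')_*,\qquad\Xi(x)(b)=\omega(xb),$$
which is compact for split inclusions (cf. \cite{BDL}).

\begin{corollary}\label{phase}
Let $\A$ be split and $O_1\Subset O_2$. There are $C,c>0$ such that for every $k\geq1$ the norm distance from $\Xi$ to the maps of rank at most $k$ is at most $Ce^{-c\sqrt{\ln k}}$.
\end{corollary}

\begin{proof}
Use $N$, $Y$ and $\delta$ from the proof of Th.~\ref{main}, and $\sigma$ and $v_n$ from Th.~\ref{abstract}. Then $\omega_{v_n}\leq C_n\,\omega\otimes\sigma$ with $\ln C_n=O(n^2)$. Let $\Omega_\sigma$ be the GNS vector of $\sigma$. By the domination there is a vector $\zeta$ in the GNS space of $\omega\otimes\sigma$ with $\|\zeta\|\leq C_n$ and
$$\omega_{v_n}(xb)=\langle\zeta,x\Omega\otimes b\Omega_\sigma\rangle,\qquad x\in N,\ b\in Y .$$
The $(k+1)$-th largest Schmidt coefficient of $\zeta$ is at most $C_n/\sqrt k$. Keeping the $k$ largest terms of the Schmidt decomposition therefore changes this bilinear form by at most $C_nk^{-1/2}\|x\|\|b\|$. Replacing $v_n$ by $\Omega$ changes it by $O(2^{-n})\|x\|\|b\|$. For large $k$, take $n$ to be the integer part of a small multiple of $\sqrt{\ln k}$, so that $C_n\leq k^{1/4}$.
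\end{proof}

\subsection{Stationary states}

Prop.~\ref{iteration} also applies to states other than products. In the next theorem the net need not be split.

\begin{theorem}\label{stationary}
Let $N$ be a von Neumann algebra with $N_\delta\subset\A(O)$ for some $\delta>0$ and some double cone $O$. Let $\phi$ be a normal state on $N_\delta$ such that $\phi(\alpha_t(x))=\phi(x)$ whenever $x\in N_r$ and $r+|t|\leq\delta$. Then $S(\omega|_N,\phi|_N)<\infty$.
\end{theorem}

\begin{proof}
Take $B_r=\A(O)'$ for all $r$, and let $\K_r$ be the set of all $\xi$ with $\omega_\xi\leq\phi$ on $N_r$. Condition (a) of Prop.~\ref{iteration} holds because $B_r$ commutes with $N_r$. Condition (b) follows from the invariance of $\phi$ and Cauchy--Schwarz, as in the proof of Th.~\ref{abstract}.

Extend $\phi$ to a normal state on $\A(O)$. Since $\A(O)$ has a separating vector, the extension is given by a unit vector $\zeta$. Since $\Omega$ is cyclic for $\A(O)'$, there is a contraction $b\in\A(O)'$ with $\langle\Omega,b\zeta\rangle>0$, and $b\zeta\in\K_\delta$. Now apply Prop.~\ref{iteration}, and then Prop.~\ref{criterion} with $M=N$.
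\end{proof}

\begin{corollary}\label{reverse}
(1) Let $\phi$ be a state of the quasi-local algebra which is normal on each local algebra and invariant under time translations, for example a locally normal KMS state. Then $S(\omega|_{\A(O)},\phi|_{\A(O)})<\infty$ for every double cone $O$.

(2) Let $\A$ be split, and let $O_1,O_2$ have spacelike separated closures. Then the reversed relative entropy $S(\omega\otimes\omega,\omega)$ on $\A(O_1)\ot\A(O_2)$ is finite.
\end{corollary}

\begin{proof}
Ad (1): Take $N=\A(O)$ in Th.~\ref{stationary}.

Ad (2): The net $\A\ot\A$ satisfies our standing assumption. Denote its vacuum state by $\omega^{(2)}$. Put $M=\A(O_1)\vee\A(O_2)$ and $N=M\ot M$. For small $\delta$, the split property identifies $M_\delta\ot M_\delta$ with the tensor product of two copies of $\A(O_1)_\delta$ and two copies of $\A(O_2)_\delta$.

Let $\vartheta$ be the automorphism of $M_\delta\ot M_\delta$ which exchanges the two copies of $\A(O_2)_\delta$. It commutes with time translation by $t$ on $M_r\ot M_r$ when $r+|t|\leq\delta$. So Th.~\ref{stationary} applies to $\phi=\omega^{(2)}\vartheta$, and $S(\omega^{(2)}|_N,\phi|_N)<\infty$.

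Now restrict both states to the algebra generated by $\A(O_1)\otimes1$ and $1\otimes\A(O_2)$. There $\omega^{(2)}(a\otimes b)=\omega(a)\omega(b)$ and $\phi(a\otimes b)=\omega(ab)$.
\end{proof}

\subsection{Singular limits}\label{singular}

At the end of the discussion of singular limits in \cite{X2}, Xu asks under what general conditions a shrinking component drops out of $S(\omega,\omega^\otimes)$. For conformal nets this follows from \cite{X3}. On Minkowski space, under our standing assumption, the split property is enough.

\begin{theorem}\label{limits}
Let $\A$ be split.

(1) $I(\A(O_r):\A(O_R)')$ tends to $0$ as $r\to0$ with $R$ fixed, and as $R\to\infty$ with $r$ fixed.

(2) In the situation of Cor.~\ref{many}, let $O_1$ shrink to a point. Then $S(\omega,\omega^\otimes)$ converges to the same quantity for $O_2,\dots,O_n$.
\end{theorem}

\begin{proof}
Ad (1): The net is irreducible because the vacuum is unique (cf. \cite{Haag}), so $\bigcap_R\A(O_R)'=\C$. It is also well known that $\bigcap_r\A(O_r)=\C$. Indeed, a self-adjoint $x$ in this intersection commutes with its spacelike translates, and by continuity with its lightlike translates. So $\langle x\Omega,U(a)x\Omega\rangle$ is real for lightlike $a$. By the spectrum condition $x\Omega$ is then invariant under all lightlike translations. Hence $x\Omega\in\C\Omega$, and $x$ is a scalar.

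By the commutation theorem for tensor products, the algebras $\A(O_r)\ot\A(O_R)'$ decrease to $1\otimes\A(O_R)'$ in the first limit and to $\A(O_r)\otimes1$ in the second. On each of these algebras $\omega=\omega\otimes\omega$. The claim follows from Th.~\ref{main} and Lemma \ref{decreasing}.

Ad (2): By (\ref{chain}), the difference of the two quantities is $I(\A(O_1):\A(O_2)\vee\dots\vee\A(O_n))$. After a translation we may assume that the limit point is the origin. Fix $R$ such that $O_R$ is spacelike to $O_2,\dots,O_n$. Once $O_1\subset O_r$, the difference is at most $I(\A(O_r):\A(O_R)')$, and (1) applies.
\end{proof}

\section{Nets on the circle and in two dimensions}\label{two}

Th.~\ref{abstract} makes no reference to spacetime, so we may take for $H$ a conformal Hamiltonian.

\begin{corollary}\label{circle}
Let $\A$ be a local M\"obius covariant net on $S^1$ with unique vacuum. If $\A$ is split, then $I(\A(I_1):\A(I_2))<\infty$ for all intervals $I_1,I_2$ with disjoint closures.
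\end{corollary}

\begin{proof}
The spectrum of $H=L_0$ consists of nonnegative integers, so every algebra has relaxation time $2$. Put $N=\A(I_1)$ and $Y=\A(I_2)$. For small $\delta$ the algebras $N_\delta,Y_\delta$ are localized in intervals with disjoint closures, so they form a split pair. Apply Lemma \ref{splitF} and Th.~\ref{abstract}.
\end{proof}

Diffeomorphism covariant nets are split by \cite{MTW}. So Cor.~\ref{circle} recovers the finiteness statement of \cite{X3} without the trace class theorem, though not the sharper estimates given there.

In two dimensions, Th.~\ref{main} shows that for massive theories the finiteness hypothesis of \cite{KF} follows from the split property, which is already assumed there. It also applies to interacting models. In a locally Fock vacuum of a $P(\phi)_2$ model (cf. \cite{GJ}), the inclusions $\A(O_r)\subset\A(O_R)$ are isomorphic to those of the free massive field, which are split by \cite{Buc}. Whenever such a vacuum is unique and has a mass gap, as at weak coupling \cite{GJS}, Lemma \ref{splitF} and (\ref{bound}) give $I(\A(O_r):\A(O_R)')<\infty$ for all $r<R$.

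\begin{remark}
For $d=2$ the sum over energy shells in the proof of Prop.~\ref{low} diverges, and this is the only place where $d\geq3$ was used. The equivalence in Th.~\ref{main} holds, with the same proof, for every two dimensional net whose local algebras have relaxation times. We do not know whether the split property alone gives finite mutual information for all gapless two dimensional nets. We also do not claim that the split property implies nuclearity: the rate in Cor.~\ref{phase} is slower than any power of $k$.
\end{remark}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{ALV} I. Arad, Z. Landau and U. Vazirani, {\it Improved one-dimensional area law for frustration-free systems}, Phys. Rev. B {\bf 85} (2012), 195145.

\bibitem{AHR} H. Araki, K. Hepp and D. Ruelle, {\it On the asymptotic behaviour of Wightman functions in space-like directions}, Helv. Phys. Acta {\bf 35} (1962), 164--174.

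\bibitem{Bor} H.-J. Borchers, {\it A remark on a theorem of B. Misra}, Commun. Math. Phys. {\bf 4} (1967), 315--323.

\bibitem{Buc} D. Buchholz, {\it Product states for local algebras}, Commun. Math. Phys. {\bf 36} (1974), 287--304.

\bibitem{BDF} D. Buchholz, C. D'Antoni and K. Fredenhagen, {\it The universal structure of local algebras}, Commun. Math. Phys. {\bf 111} (1987), 123--135.

\bibitem{BDL} D. Buchholz, C. D'Antoni and R. Longo, {\it Nuclear maps and modular structures. I. General properties}, J. Funct. Anal. {\bf 88} (1990), 233--250.

\bibitem{BW} D. Buchholz and E. H. Wichmann, {\it Causal independence and the energy-level density of states in local quantum field theory}, Commun. Math. Phys. {\bf 106} (1986), 321--344.

\bibitem{DL} S. Doplicher and R. Longo, {\it Standard and split inclusions of von Neumann algebras}, Invent. Math. {\bf 75} (1984), 493--536.

\bibitem{Fre} K. Fredenhagen, {\it A remark on the cluster theorem}, Commun. Math. Phys. {\bf 97} (1985), 461--463.

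\bibitem{GJ} J. Glimm and A. Jaffe, {\it The $\lambda(\phi^4)_2$ quantum field theory without cutoffs. III. The physical vacuum}, Acta Math. {\bf 125} (1970), 203--267.

\bibitem{GJS} J. Glimm, A. Jaffe and T. Spencer, {\it The Wightman axioms and particle structure in the $P(\phi)_2$ quantum field model}, Ann. of Math. {\bf 100} (1974), 585--632.

\bibitem{Haag} R. Haag, {\it Local Quantum Physics}, second edition, Springer, 1996.

\bibitem{HT} A. Henriques and J. Tener, {\it A genus zero functorial CFT associated to the vacuum sector of a conformal net}, arXiv:2608.24437.

\bibitem{HS} S. Hollands and K. Sanders, {\it Entanglement Measures and Their Properties in Quantum Field Theory}, SpringerBriefs in Mathematical Physics {\bf 34}, Springer, 2018.

\bibitem{Kos} H. Kosaki, {\it Relative entropy of states: a variational expression}, J. Operator Theory {\bf 16} (1986), 335--348.

\bibitem{KF} J. Kudler-Flam, {\it Proof of the entropic $c$-theorem}, arXiv:2610.40874.

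\bibitem{LX} R. Longo and F. Xu, {\it Relative entropy in CFT}, Adv. Math. {\bf 337} (2018), 139--170.

\bibitem{MTW} V. Morinelli, Y. Tanimoto and M. Weiner, {\it Conformal covariance and the split property}, Commun. Math. Phys. {\bf 357} (2018), 379--406.

\bibitem{OP} M. Ohya and D. Petz, {\it Quantum Entropy and Its Use}, Springer, 1993.

\bibitem{PW} L. Panebianco and B. Wegener, {\it Modular nuclearity and entanglement measures}, arXiv:2110.05823.

\bibitem{Tak} M. Takesaki, {\it Theory of Operator Algebras I, II}, Springer, 1979 and 2003.

\bibitem{Uhl} A. Uhlmann, {\it The ``transition probability'' in the state space of a $*$-algebra}, Rep. Math. Phys. {\bf 9} (1976), 273--279.

\bibitem{X1} F. Xu, {\it Some results on relative entropy in quantum field theory}, arXiv:1810.10642.

\bibitem{X2} F. Xu, {\it On relative entropy and global index}, arXiv:1812.01119.

\bibitem{X3} F. Xu, {\it Mutual information and the global index for conformal nets}, arXiv:2612.01718.

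\end{thebibliography}
}

\end{document}
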